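\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Nm}{\mathbf N}
\newcommand{\Lalg}{L^{\rm alg}}
\newcommand{\Sha}{\mathrm{Sha}}
\DeclareMathOperator{\ord}{ord}
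\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{On the indivisibility of central Hecke $L$-values: Non-abelian base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If an odd prime of good reduction does not divide the algebraic part of the central $L$-value of a CM elliptic curve over $\Q$, we show that the same holds over infinitely many totally real $S_n$-fields of each degree $n$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $E/\Q$ be an elliptic curve with complex multiplication, and let $p$ be an odd prime of good reduction that does not divide the algebraic part of $L(E,1)$. The purpose of this article is to show that, for every $n\geq2$, this indivisibility persists over infinitely many totally real fields of degree $n$ with Galois group $S_n$. In \S\ref{sec_towers} we deduce a non-vanishing theorem for all $p$-power twists over these fields.

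The proof occupies \S\ref{sec_main}. It starts from the algebra $\Q^n$, over which the $L$-value factors as $L(E,1)^n$, and deforms this algebra into a field. We construct a modular form of weight $n^2/2$ whose coefficients are sums of multiples of square roots of central values over \'etale algebras of degree $n$. With a suitable level structure at an auxiliary prime $\ell$, only fields contribute at the cusp $\infty$. At another cusp the algebra we started from appears, with the weight $\#E(\FF_\ell)^{n-1}$. The $q$-expansion principle compares the two cusps.

Precise statements require some notation, which we fix first.

\subsection{The set-up}
Throughout, $p$ is an odd prime and $\ord_p$ denotes a fixed extension of the $p$-adic valuation to $\C$, with $\ord_p(0)=\infty$. The letters $r$ and $\ell$ denote rational primes, and $\A$ is the adele ring of $\Q$.

\subsubsection{Hecke characters}
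Let $k$ be an imaginary quadratic field of discriminant $d_k$. Let $\chi$ be a unitary Hecke character of $k$ of conductor $\ff$. We assume that $\chi_\infty(z)=(z/|z|)^{\pm1}$ and that the restriction of $\chi$ to $\A^\times$ is the quadratic character of $k$. Put $\psi(\mathfrak a)=\chi(\mathfrak a)\Nm\mathfrak a^{1/2}$. If $\ell\nmid\Nm\ff$ splits in $k$ as $\fl\bar\fl$, then $\psi(\fl)\psi(\bar\fl)=\ell$, and we set
\[
N_\ell:=(1-\psi(\fl))(1-\psi(\bar\fl))\neq0 .
\]

\subsubsection{\'Etale algebras}
A \emph{totally real algebra} is a finite product $F$ of totally real number fields. We write $D_F$ for its discriminant, $F_k:=F\otimes k$, and $\chi_F:=\chi\circ\Nm_{F_k/k}$. All $L$-functions are taken without archimedean factors. Define
\[
\cL(F):=D_F^{1/2}\,L(\tfrac12,\chi_F),\qquad\text{so that}\qquad \cL(F\times F')=\cL(F)\,\cL(F').
\]
An \emph{$S_n$-field} is a field of degree $n$ whose Galois closure has group $S_n$.

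\subsubsection{$L$-values and periods}
If $E/\Q$ has CM by an order of $k$, its Hecke character is a character $\psi$ as above, its conductor is $N_E=|d_k|\Nm\ff$, and $N_\ell=\#E(\FF_\ell)$. Let $\Omega_E$ be the volume of $E(\R)$ for a N\'eron differential. For a totally real field $F$ of degree $n$, put
\[
\Lalg(E/F):=\frac{D_F^{1/2}\,L(E/F,1)}{\Omega_E^{\,n}}=\frac{\cL(F)}{\Omega_E^{\,n}} .
\]
This number is rational (cf. \cite{Blasius}). If it is non-zero and the primes dividing $N_E$ split completely in $F$, the Birch and Swinnerton-Dyer conjecture predicts that
\begin{equation}\label{eq_BSD}
\Lalg(E/F)=\frac{\#\Sha(E/F)\cdot\prod_r c_r(E)^n}{\#E(F)^2},
\end{equation}
where the $c_r(E)$ are the Tamagawa numbers of $E/\Q$.

\subsection{The indivisibility problem}
One expects a given prime to divide the order of the Tate--Shafarevich group for only some members of a family. In view of \eqref{eq_BSD}, this raises the following question: given $E$, $p$ and $n$ with $p\nmid\Lalg(E/\Q)$, are there infinitely many $S_n$-fields $F$ with $p\nmid\Lalg(E/F)$?

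\subsubsection{Quadratic and abelian families}
For $n=2$ this is a question about quadratic twists. It was studied by Ono--Skinner \cite{OS} and Bruinier \cite{Bruinier} through Waldspurger's theorem; see \cite{LM,Hoang} for recent work on the analogous question for class groups of quadratic extensions. Indivisibility of Hecke $L$-values is also known in towers of abelian twists over a fixed CM field \cite{Hida,Finis,Hsieh,Tanaka}. These methods vary an abelian character, and they do not reach $S_n$-fields of large degree. Over such fields, Lemke Oliver and Thorne \cite{LOT} have results in the opposite direction, on the growth of the rank. We know of no earlier answer to the question above for general $n$.

\subsubsection{Main results}
We answer it for every $n$, at ordinary and supersingular primes alike.

\begin{theorem}[Theorem~\ref{thm_Sn}]\label{thm_A}
Let $E/\Q$ be a CM elliptic curve with $L(E,1)\neq0$, and let $p$ be an odd prime of good reduction. Let $n\geq2$ and let $S$ be a finite set of primes. For large $x$, there are at least $x^{1/(5n^2)}$ totally real $S_n$-fields $F$ with $D_F\leq x$, in which the primes of $S$ split completely, such that
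\[
\ord_p\Lalg(E/F)\leq n\cdot\ord_p\Lalg(E/\Q).
\]
In particular, if $p$ does not divide the numerator of $\Lalg(E/\Q)$, it does not divide that of $\Lalg(E/F)$.
\end{theorem}

For example, the curve $y^2=x^3-x$ has $\Lalg(E/\Q)=1/8$, so the last assertion applies to it for every odd $p$ and every $n$. The theorem concerns $L$-values. The vanishing of $\Sha(E/F)[p]$ that it suggests depends on \eqref{eq_BSD}, which we do not prove.

\subsubsection{}
Theorem~\ref{thm_A} follows by induction from a statement that replaces any totally real algebra by a field.

\begin{theorem}[proved in \S\ref{subsec_assembly}]\label{thm_B}
Let $A$ be a totally real algebra of degree $n\geq2$ with $\cL(A)\neq0$, and let $S$ be a finite set of primes. There is a constant $C$ such that, for every prime $\ell>C$ that splits completely in $A_k$, there is a totally real field $F$ of degree $n$ with the following properties:
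\begin{enumerate}
\item[i)] $F\otimes\Q_r\cong A\otimes\Q_r$ for all $r\in S$;
\item[ii)] $\ell$ is totally ramified in $F$, and $D_F\leq C\ell^{5n(n-1)}$;
\item[iii)] $\ord_p\cL(F)\leq\ord_p\cL(A)+2(n-1)\ord_pN_\ell$.
\end{enumerate}
\end{theorem}

\subsubsection{}
Our modular form is a theta series on the space of Hermitian matrices; for $n=2$ it is essentially the series of Gross \cite{Gross}. The link with $L$-values is Yang's formula \cite{Yang}, which was applied to maximal tori of unitary groups in \cite{BFGYYZ}. Comparing two cusps modulo $p$ is the method of \cite{Bruinier} in degree $2$, and our test function at $\ell$ is modelled on the affine generic characters of \cite{GrossReeder}. The main new ingredient is the exact local identity of Proposition~\ref{prop_local}.

\subsubsection{}
At an ordinary prime, indivisibility of one value forces many others to be non-zero.

\begin{corollary}[Corollary~\ref{cor_towers} below]
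Let $E$ be as in Theorem~\ref{thm_A}. Suppose that $p\geq5$ is a good ordinary prime, that $a_p(E)\not\equiv1\pmod p$ and that $\ord_p\Lalg(E/\Q)=0$. For every $n\geq2$ there are infinitely many totally real $S_n$-fields $F$ such that $\Lalg(E/F)$ is a $p$-adic unit and $E$ has analytic and algebraic rank zero over every layer of the cyclotomic $\Z_p$-extension of $F$.
\end{corollary}

\section{Theta functions and their periods}\label{sec_theta}
This section collects what we need about theta functions on unitary groups and theta series of lattices.

Let $\cO\subset\C$ be the ring of algebraic numbers that are integral at \emph{every} prime above $p$. It is stable under complex conjugation, and $\ord_p\geq0$ on it. The values of $\chi$ on ideals prime to $p\ff$ are units of $\cO$.

\subsection{The Weil representation}
Fix $\delta\in k^\times$ with $\bar\delta=-\delta$. Let $F$ be a totally real algebra, and let $W$ be a free $F_k$-module with a non-degenerate Hermitian form $h$. We view $U(W)$ as a group over $\Q$, and $W$ as a symplectic space over $\Q$ for the form $\Tr_{F_k/\Q}(\delta h)$.

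Given a polarization $W=Y\oplus Y'$, the adelic Heisenberg group of $W$ acts on $\omega=\cS(Y\otimes\A)=\bigotimes_v\omega_v$ through the standard additive character $\mathbf e$ of $\A/\Q$. Put $\theta(\phi)=\sum_{y\in Y}\phi(y)$. We give $\omega$ the $L^2$-norm for the Tamagawa measure, factored so that a fixed lattice in $Y$ has volume $1$ at every prime. A rational change of polarization preserves $\theta$ and this norm.

\subsubsection{}\label{subsubsec_weil}
By \cite{GR,Kudla,HKS}, the character $\chi_F$ gives a unitary action of $U(W)(\A)$ on $\omega$, compatible with its action on the Heisenberg group, such that:
\begin{enumerate}
\item[(a)] $\theta$ is invariant under $U(W)(\Q)$;
\item[(b)] if a finite place $w$ of $F$ splits in $F_k$ as $\fw\bar\fw$, then in the model $\omega_w=\cS(W_\fw)$ we have
\[
\omega_w(g)\phi(x)=\chi_{F,\fw}(\det g)\,|\det g|^{-1/2}\phi(g^{-1}x),\qquad g\in\GL(W_\fw).
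\]
\end{enumerate}

\begin{lemma}\label{lemma_unique}
\begin{enumerate}
\item[i)] The action is determined by {\rm(a)}, together with {\rm(b)} above the primes that split in $k$.
\item[ii)] Let $\sigma$ be an antilinear involution of $W$ with $h(\sigma x,\sigma y)=\overline{h(x,y)}$, and take for $Y,Y'$ its eigenspaces for $+1,-1$. Then $\overline{\omega(g)\phi}=\omega(\sigma g\sigma)\bar\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two such actions differ by an automorphic character of $U(W)$ that is trivial at the primes split in $k$. By strong approximation for $SU(W)$, it has the form $\xi\circ\det$. The Hecke character $x\mapsto\xi(x/\bar x)$ of $F_k$ is trivial at almost all places of degree one, hence trivial. This proves (i).

Complex conjugation of functions carries the Heisenberg action of $x\in W$ to that of $\sigma x$. So $\phi\mapsto\overline{\omega(\sigma g\sigma)\bar\phi}$ is another compatible action, and it satisfies (a). Condition (b) says that $g$ multiplies the $W_{\bar\fw}$-invariant functional by $\chi_{F,\fw}(\det g)|\det g|^{-1/2}$. Equivalently, it multiplies the $W_\fw$-invariant functional by $\chi_{F,\fw}(\det g)|\det g|^{1/2}$. Now $\sigma$ exchanges $W_\fw$ with $W_{\bar\fw}$ and inverts $\det g$, while complex conjugation inverts $\chi$. The new action therefore satisfies (b), and (ii) follows from (i).
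\end{proof}

\subsubsection{Integral structures}\label{subsubsec_integral}
For $r\nmid2p$, let $\omega_r(\cO)$ be the module of $\cO$-valued functions in $\omega_r$. The unitary intertwiners between different polarizations of $W\otimes\Q_r$ are composed of linear substitutions, multiplications by characters of second degree and partial Fourier transforms. These operators and their inverses are defined over $\Z[\mu_{r^\infty},r^{-1/2}]\subset\cO$. We may therefore compute $\omega_r(\cO)$ in any polarization. For the same reason, every operator $\omega_r(g)$ carries $\omega_r(\cO)$ to a scalar multiple of itself.

\subsection{Toric periods and central values}
Suppose now that $W$ has rank one over $F_k$, so that $T=U(W)$ is a torus. Write $T_r=T(\Q_r)$, and let $T_r^c$ be its maximal compact subgroup. We give $T(\R)$ and each $T_r^c$ volume $1$, and put
\[
P(\phi):=\int_{T(\Q)\backslash T(\A)}\theta(\omega(t)\phi)\,dt .
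\]
For $r\nmid 2d_k\Nm\ff$, a vector of $\omega_r$ is called \emph{spherical} if it has norm $1$ and is fixed, under the Heisenberg action, by a self-dual $O_{F_k}\otimes\Z_r$-lattice of $W\otimes\Q_r$. Let $\epsilon$ be the quadratic character of $F_k/F$.

The next statement combines the dichotomy theorem for $U(1)$ with the Rallis inner product formula; see \cite{Rogawski,HKS,Yang}.

\begin{theorem}[Rogawski, Harris--Kudla--Sweet, Yang]\label{thm_yang}
\leavevmode
\begin{enumerate}
\item[i)] Let $w$ be a place of $F$ that does not split in $F_k$. The space of $U(W_w)$-invariants in $\omega_w$ has dimension at most $1$. It is non-zero for exactly one of the two isometry classes of Hermitian lines $W_w$. If $w$ is real, this class is given by a sign that depends only on $\chi_\infty$ and $\delta$, and the invariant vector is the Gaussian. If $w$ is finite and prime to $2d_k\Nm\ff$, it is the class that has a self-dual lattice, and the invariant vector is the one fixed by this lattice.
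\item[ii)] If $L(\frac12,\chi_F)\neq0$, then $P\neq0$ for some Hermitian line $W$ over $F_k$.
\item[iii)] Let $S$ be a finite set containing the primes that divide $2d_k\Nm\ff$. Let $\phi=\otimes\phi_v$, where $\phi_\infty$ is a $T(\R)$-invariant vector of norm $1$ and $\phi_r$ is spherical for $r\notin S$. If $F$ is a product of $s$ fields, then
\[
|P(\phi)|^2=2^{-s}\vol(T(\Q)\backslash T(\A))\,\frac{L^S(\frac12,\chi_F)}{L^S(1,\epsilon)}\prod_{r\in S}\int_{T_r}\langle\omega_r(t)\phi_r,\phi_r\rangle\,dt .
\]
\end{enumerate}
\end{theorem}

We choose the sign of $\delta$ so that the real class in (i) is the positive definite one.

\subsubsection{}
Up to a power of $2$, the volume in (iii) is the relative class number of $F_k/F$ divided by the number of roots of unity in $F_k$. By the class number formula, it lies in $2^\Z\pi^{-n}(|D_{F_k}|/D_F)^{1/2}L(1,\epsilon)$, where $n=[F:\Q]$. Hence
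\begin{equation}\label{eq_period}
|P(\phi)|^2\in2^\Z\cdot\cL(F)\cdot\frac{|D_{F_k}|^{1/2}}{\pi^nD_F}\prod_{r\in S}\frac{L_r(1,\epsilon)}{L_r(\frac12,\chi_F)}\int_{T_r}\langle\omega_r(t)\phi_r,\phi_r\rangle\,dt .
\end{equation}
The number $|D_{F_k}|/D_F^2$ is the norm of the relative discriminant, so it depends only on the algebras $F\otimes\Q_r$ for $r\mid d_k$.

\begin{lemma}\label{lemma_generator}
Let $r\nmid2pd_k\Nm\ff$. If the $\cO$-module of $T_r^c$-invariants in $\omega_r(\cO)$ is non-zero, it is spanned by the $T_r$-translates of a spherical vector.
\end{lemma}

\begin{proof}
Choose a polarization $W_w=Y_w\oplus Y_w'$ by $F_w$-lines for each $w\mid r$. Then $\omega_r(\cO)$ is the tensor product of the free $\cO$-modules $\cS(Y_w,\cO)$, and we may treat each $w$ separately. If $w$ is not split, take the polarization compatible with the self-dual lattice of Theorem~\ref{thm_yang}(i). The invariants are then the multiples of the indicator function of a lattice in $Y_w$. If $w$ is split, take $Y_w=W_\fw$. The invariants are spanned by the indicator functions of the lattices in $Y_w$, and by (b) these are translates of one another up to units of $\cO$. In both cases, the indicator functions have norm in $r^{\Z/2}\subset\cO^\times$.
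\end{proof}

\subsection{The \texorpdfstring{$q$}{q}-expansion principle}
Let $(L,Q)$ be a positive definite even lattice of rank $d$ and level $N$. Let $\Psi$ be a complex function on $L^\vee/L$, viewed as a Schwartz function on $L\otimes\A_f$. Put
\[
\Theta_\Psi=\sum_{x\in L^\vee}\Psi(x)\,q^{Q(x)}=\sum_ta_t(\Psi)\,q^t .
\]
We write $\cF_\ell\Psi$ for the Fourier transform of $\Psi$ in the $\ell$-adic variable, taken with the self-dual measure.

\begin{proposition}\label{prop_qexp}
Let $\ell\nmid2p$, and suppose that $a_{t_0}(\cF_\ell\Psi)\neq0$. There is an exponent $t=O_d(N^2)$ with
\[
\ord_pa_t(\Psi)\leq\ord_pa_{t_0}(\cF_\ell\Psi).
\]
\end{proposition}

\begin{proof}
If $d$ is odd, add to $L$ the lattice $\Z$ with the form $x^2$ and the indicator function of $\widehat\Z$. This multiplies both theta series by $\sum q^{x^2}\in\Z[[q]]^\times$. It changes neither their minimal valuations nor the first exponents at which these are attained. So we may assume that $d$ is even.

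Then $\Theta_\Psi\in M_{d/2}(\Gamma(N))$, and $\SL_2(\Z)$ acts on these theta series through the Weil representation of $\SL_2(\Z/N)$. Choose $\gamma\in\SL_2(\Z)$ congruent to the appropriate Weyl element modulo the $\ell$-part of $N$, and to $1$ modulo the rest of $N$. Then $\Theta_\Psi|\gamma$ is $\Theta_{\cF_\ell\Psi}$ times a root of unity.

Let $R$ be the valuation ring of $\ord_p$ in $\Q(\mu_N)$, and let $M$ be the module of forms in $M_{d/2}(\Gamma(N))$ whose expansion at $\infty$ has coefficients in $R$. An $R$-basis $f_1,\dots,f_s$ of $M$ is a $\C$-basis of $M_{d/2}(\Gamma(N))$. Since $\gamma\equiv1$ modulo the $p$-part of $N$, we have $M|\gamma=M$ by \cite[VII, Corollaire 3.12]{DR}. By Sturm's bound \cite{Sturm}, the reductions of the $f_i$ stay linearly independent when truncated at the exponent $dN^2/24$. For complex $c_i$, it follows that the minimal valuation of a coefficient of $\sum c_if_i$ is $\min\ord_pc_i$, and that it is attained in this range. As $\gamma$ acts through $\GL_s(R)$, this minimum is the same for $\Theta_\Psi$ and $\Theta_\Psi|\gamma$.
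\end{proof}

\section{From \'etale algebras to fields}\label{sec_main}
We now prove Theorems~\ref{thm_B} and~\ref{thm_A}. The computation at the auxiliary prime comes first, since it is independent of the global construction.

\subsection{A local identity}\label{subsec_local}
Let $n\geq2$. A \emph{chain} is a sequence $(\Lambda_i)_{i\in\Z}$ of lattices in $\Q_\ell^n$, where $\Lambda_{i+1}\subset\Lambda_i$ has index $\ell$ and $\Lambda_{i+n}=\ell\Lambda_i$. Fix a chain $(L_i)$ with $L_0=\Z_\ell^n$, and let $I$ be its stabilizer. Then $g\mapsto(gL_i)$ identifies $\GL_n(\Q_\ell)/I$ with the set of chains.

\subsubsection{}
Put $\fP^j=\{X: XL_i\subset L_{i+j}\text{ for all }i\}$. The annihilator of $\fP^j$ under the pairing $\tr(XY)\bmod\ell\Z_\ell$ is $\fP^{1-j}$. Choose bases of the lines $L_i/L_{i+1}$ that are compatible with multiplication by $\ell$. Elements $X\in\fP^1$ and $Y\in\fP^{-1}$ then have coordinates $x_i,y_i\in\FF_\ell$, indexed by $i\in\Z/n$, given by the induced maps
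\[
x_i:L_{i-1}/L_i\to L_i/L_{i+1},\qquad y_i:L_i/L_{i+1}\to L_{i-1}/L_i .
\]
We have $\tr(XY)\equiv\sum x_iy_i\pmod\ell$, and $y_i=0$ if and only if $YL_i\subset L_i$.

Let $\Phi_\ell$ be the indicator function of $\ell^{-1}\{X\in\fP^1:x_1\cdots x_n=1\}$. It is invariant under conjugation by $I$. If $\Phi_\ell(X)\neq0$, then $\ell X$ maps each $L_i$ onto $L_{i+1}$, so the characteristic polynomial of $\ell X$ is an Eisenstein polynomial. The Fourier transform $\widehat\Phi_\ell$ for the trace pairing is supported on $\fP^{-1}$, where
\[
\widehat\Phi_\ell(Y)=c\sum_{x_1\cdots x_n=1}\mathbf e_\ell\Bigl(\ell^{-1}\sum x_iy_i\Bigr)
\]
with $c$ a power of $\ell$. If exactly $s\geq1$ of the $y_i$ vanish, we can eliminate one of the corresponding $x_i$ and obtain
\begin{equation}\label{eq_weight}
\widehat\Phi_\ell(Y)=c\,(\ell-1)^{s-1}(-1)^{n-s}.
\end{equation}

\begin{proposition}\label{prop_local}
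Let $Y=\mathrm{diag}(a_1,\dots,a_n)$, where the $a_i\in\Z_\ell$ are distinct modulo $\ell$. Let $e=(1,\dots,1)$, and let $u\in\C$ satisfy $|u|=\ell^{-1/2}$. Then
\[
(1-u)^n\sum_{\substack{g\in\GL_n(\Q_\ell)/I\\ e\in gL_0}}\widehat\Phi_\ell(g^{-1}Yg)\,u^{-\ord_\ell\det g}=c\,\bigl((1-u)(\ell-u^{-1})\bigr)^{n-1}.
\]
\end{proposition}

\begin{proof}
The sum runs over the chains with $e\in\Lambda_0$ and $Y\Lambda_i\subset\Lambda_{i-1}$ for all $i$. Call a lattice \emph{stable} if $Y$ preserves it. The stable lattices are those of the form $\bigoplus\ell^{-m_i}\Z_\ell$. Each of our chains has a stable member, since otherwise $Y\Lambda_i=\Lambda_{i-1}$ and $\det Y\notin\Z_\ell$. So \eqref{eq_weight} applies.

\emph{Blocks.} Let $M\subset M'$ be consecutive stable members. Then $M'/M\cong\FF_\ell^B$ for a non-empty subset $B$ of $\{1,\dots,n\}$; put $b=\#B$. The members strictly between $M$ and $M'$ are not stable, so their images in $M'/M$ are the spans $\langle w,Yw,\dots,Y^{j-1}w\rangle$ for a cyclic vector $w$. Such a vector is an element of $(\FF_\ell^\times)^B$, and it is determined up to a scalar. Conversely, every cyclic vector gives an admissible flag. There are thus $(\ell-1)^{b-1}$ ways of filling this \emph{block}. By \eqref{eq_weight}, the weight of a chain is $c/(\ell-1)$ times the product of $(\ell-1)(-1)^{b-1}$ over the blocks in one period.

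Now let $M=\bigoplus\ell^{-m_i}\Z_\ell$, $M'$ and $B$ belong to the block with $M\subset\Lambda_0\subsetneq M'$, and put $j=\dim\Lambda_0/M$. Thus $0\leq j<b$, and the power of $u$ attached to the chain is $u^{j+\sum m_i}$. The other blocks lie between $\ell M'$ and $M$. They correspond to an ordered partition of the complement of $B$. Summed over its fillings, a partition with $t$ parts has weight $(\ell-1)^{n-b}(-1)^{n-b-t}$. The sum of $(-1)^t$ over the ordered partitions of a set of size $n-b$ is $(-1)^{n-b}$. So the other blocks contribute $(\ell-1)^{n-b}$ in total. We absorb the factor $\ell-1$ of the block $B$ by summing over the vectors $w$ in place of their lines.

\emph{The condition $e\in\Lambda_0$.} It says that $e\in M'$, and that the class of $e$ in $M'/M$ is $R(Y)w$ for a polynomial $R\in\FF_\ell[x]$ of degree less than $j$. This polynomial, which may be zero, is unique. For fixed $B$, $j$ and $R$, the conditions on $m_i$ and $w_i$ are independent for different $i$:
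\begin{itemize}
\item if $i\notin B$, then $m_i\geq0$;
\item if $i\in B$ and $R(a_i)=0$, then $m_i\geq0$ and $w_i$ is arbitrary;
\item if $i\in B$ and $R(a_i)\neq0$, then $m_i=-1$ and $w_i$ is determined.
\end{itemize}
Put $\mu=(\ell-1)/(1-u)$ and $\nu=u^{-1}$. The sum in the statement converges absolutely, and it equals $c\Sigma/(\ell-1)$, where
\[
\Sigma=\sum_B(-1)^{b-1}\mu^{n-b}\sum_{j=0}^{b-1}u^j\sum_{\deg R<j}\ \prod_{i\in B}\bigl(\nu+(\mu-\nu)\mathbf 1_{R(a_i)=0}\bigr).
\]

\emph{Evaluation.} Expand the product over the subsets $D\subset B$, and put $d=\#D$. Exactly $\ell^{\max(j-d,0)}$ polynomials $R$ vanish at the $a_i$ with $i\in D$. Therefore
\[
\Sigma=-\sum_{D\subset B}\mu^{n-b}(\nu-\mu)^d(-\nu)^{b-d}\left(\frac{1-u^d}{1-u}+u^d\,\frac{1-(\ell u)^{b-d}}{1-\ell u}\right),
\]
where we may include $B=\emptyset$ because its term is zero. With $H(x,y)=(\mu+(\nu-\mu)x-\nu y)^n$, the multinomial theorem gives
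\[
\Sigma=-\frac{H(1,1)-H(u,1)}{1-u}-\frac{H(u,1)-H(u,\ell u)}{1-\ell u}.
\]
Finally, $H(1,1)=H(u,\ell u)=0$ and $H(u,1)=(\ell-u^{-1})^n$. Hence $\Sigma=(\ell-1)(\ell-u^{-1})^{n-1}/(1-u)$, which is the assertion.
\end{proof}

\subsection{Orbital sums on Hermitian matrices}\label{subsec_global}
Let $A$ and $S$ be as in Theorem~\ref{thm_B}. We are free to enlarge $S$.

\subsubsection{The unitary group}
By Theorem~\ref{thm_yang}(ii), there is $a\in A^\times$ such that the period $P_0$ of the Hermitian line $(A_k,ax\bar y)$ is non-zero. By part (i) of that theorem, $a$ is totally positive. Let $V$ be the $k$-vector space $A_k$ with the positive definite form $h(x,y)=\Tr_{A_k/k}(ax\bar y)$. Put $G=U(V)$. Let $\sigma$ be complex conjugation on $A_k$, and realize the Weil representation of $G$ on $\cS(A\otimes\A)$.

Let $\fh$ be the $\Q$-space of self-adjoint endomorphisms of $V$. It has dimension $n^2$, and conjugation by $G$ preserves the positive definite form $Q(X)=\frac12\tr X^2$.

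Suppose that $X\in\fh$ has distinct eigenvalues. Then $F=\Q[X]$ is a totally real algebra of degree $n$, and $V$ is free of rank one over $F_k$. We have $h=\Tr_{F_k/k}\circ h_X$ for a unique Hermitian form $h_X$ over $F_k$, whose unitary group $T_X$ is the centralizer of $X$ in $G$. By Lemma~\ref{lemma_unique}(i), the restriction of $\omega$ to $T_X(\A)$ is the Weil representation of $(V,h_X)$. We write $P_X$ for its period.

Let $X_0$ be multiplication by an integral generator of $A$. Let $f_0$ be its characteristic polynomial, $\fo_0$ its $G(\Q)$-orbit and $T_0$ its centralizer. Then $P_{X_0}=P_0$.

\subsubsection{The theta function}
Choose $\phi=\otimes\phi_v$ with $P_0(\phi)\neq0$. After averaging, we may assume that $\phi_\infty$ is the positive Gaussian of norm $1$ and that each $\phi_r$ is $T_{0,r}^c$-invariant. The Gaussian spans a $G(\R)$-stable line on which the maximal torus $T_0(\R)$ acts trivially, so it is fixed by $G(\R)$. By Lemma~\ref{lemma_unique}(ii), the real and imaginary parts of $\phi_r$ are again $T_{0,r}^c$-invariant. We may therefore take all $\phi_r$ real, and then $P_0(\phi)$ is real.

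Put $V_\Z=O_A\otimes O_k$. Let $G(\Z_r)$ and $\fh(\Z_r)$ consist of the elements that preserve $V_\Z\otimes\Z_r$. We enlarge $S$ so that it contains the primes dividing $2pd_k\Nm\ff\cdot\mathrm{disc}(f_0)$, and so that for $r\notin S$:
\begin{itemize}
\item $V_\Z\otimes\Z_r$ is self-dual, both for $h$ and for the symplectic form;
\item $\phi_r$ is the indicator function of $O_A\otimes\Z_r$, is spherical, and is fixed by $G(\Z_r)$.
\end{itemize}

\begin{lemma}\label{lemma_stable}
For $r\notin S$, the group $G(\Q_r)$ preserves $\omega_r(\cO)$.
\end{lemma}

\begin{proof}
If $r$ splits in $k$, use (b) of \S\ref{subsubsec_weil}. Suppose that $r$ is inert. By \S\ref{subsubsec_integral}, the obstruction is a homomorphism $G(\Q_r)\to\C^\times/\cO^\times$. It is trivial on $G(\Z_r)$, which fixes $\phi_r$, and on the perfect group $SU(V)(\Q_r)$. These two groups generate $G(\Q_r)$.
\end{proof}

\subsubsection{Test functions}
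For $r\in S$, choose a compact open subgroup $U_r\subset G(\Q_r)$ that fixes $\phi_r$ and is normalized by $\sigma$. Choose also a compact open neighbourhood $\cN_r$ of $X_0$ in $O_A\otimes\Z_r$, so small that its elements have separable and pairwise different characteristic polynomials. The set of $U_r$-conjugates of elements of $\cN_r$ is compact and open in $\fh(\Q_r)$. Let $\Phi_r$ be its indicator function. Put
\[
\kappa:=P_0(\phi)\prod_{r\in S}[T_{0,r}^c:T_{0,r}\cap U_r]\ \in\R^\times .
\]

Let $\ell\notin S$ split completely in $A_k$, and choose $\fl\mid\ell$ in $k$. Restriction to $V_\fl=A\otimes\Q_\ell=\Q_\ell^n$ identifies $G(\Q_\ell)$ with $\GL_n(\Q_\ell)$ and $\fh(\Q_\ell)$ with $M_n(\Q_\ell)$. It takes $X_0$ to a diagonal matrix as in Proposition~\ref{prop_local}. For $r\notin S\cup\{\ell\}$, let $U_r=G(\Z_r)$ and let $\Phi_r$ be the indicator function of $\fh(\Z_r)$.

At $\ell$ we allow any open subgroup $U_\ell\subset G(\Z_\ell)$ and any $U_\ell$-invariant, $\cO$-valued Schwartz function $\Phi'$. When $\Phi'$ is $\Phi_\ell$ or $\widehat\Phi_\ell$, we take $U_\ell=I$. Put $U=\prod U_r$ and $\Phi=\Phi'\otimes\bigotimes_{r\neq\ell}\Phi_r$. For a $G(\Q)$-orbit $\fo\subset\fh$, define
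\[
J(\fo,\Phi'):=\frac1{\vol(U)}\int_{G(\Q)\backslash G(\A_f)}\theta(\omega(g)\phi)\sum_{X\in\fo}\Phi(g^{-1}Xg)\,dg .
\]
This is a finite sum, because $G(\R)$ is compact and $Q$ is definite. By the conditions at $S$, it vanishes unless the elements of $\fo$ have distinct eigenvalues.

\subsubsection{Unfolding}
Let $X\in\fo$ have distinct eigenvalues, and write $T=T_X$. Unfolding the integral gives
\begin{equation}\label{eq_unfold}
J(\fo,\Phi')=P_X\Bigl(\phi_\infty\otimes\bigotimes_r\xi_r\Bigr),\qquad
\xi_r=\sum_{g\in T_r\backslash G(\Q_r)/U_r}\Phi_r(g^{-1}Xg)\sum_{t\in T_r^c/(T_r\cap gU_rg^{-1})}\omega_r(tg)\phi_r ,
\end{equation}
with $\Phi'$ in place of $\Phi_r$ when $r=\ell$. Each $\xi_r$ is $T_r^c$-invariant. It depends on the choice of representatives $g$, but the period does not.

Suppose that $r\notin S\cup\{\ell\}$, that $X\in\fh(\Z_r)$, and that the discriminant of $X$ is an $r$-adic unit. A self-dual lattice that is stable under $X$ is then a fractional ideal of the unramified algebra $F_k\otimes\Q_r$. It is thus a $T_r$-translate of $V_\Z\otimes\Z_r$, and we can take
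\begin{equation}\label{eq_unramified}
\xi_r=\phi_r .
\end{equation}

\begin{proposition}\label{prop_bound}
Suppose that $J(\fo,\Phi')\neq0$. Let $X\in\fo$ and $F=\Q[X]$. Then:
\begin{enumerate}
\item[i)] $F\otimes\Q_r\cong A\otimes\Q_r$ for all $r\in S$;
\item[ii)] $2\ord_p\bigl(J(\fo,\Phi')/\kappa\bigr)\geq\ord_p\cL(F)-\ord_p\cL(A)$;
\item[iii)] $J(\fo',\Phi')=0$ for every other orbit $\fo'$ with the same characteristic polynomial.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r\in S$. There is $g_r\in G(\Q_r)$ with $g_r^{-1}Xg_r\in\cN_r$, and this element of $\cN_r$ is determined by its characteristic polynomial. Conjugation by $g_r$ identifies $A\otimes\Q_r$ with $F\otimes\Q_r$ and $T_{0,r}$ with $T_r$. This proves (i). It also shows that only the double coset of $g_r$ contributes to $\xi_r$, so that
\[
\xi_r=[T_{0,r}^c:T_{0,r}\cap U_r]\cdot\omega_r(g_r)\phi_r\qquad(r\in S).
\]

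For $r\notin S$, the vector $\xi_r$ is non-zero, and it lies in $\omega_r(\cO)$ by Lemma~\ref{lemma_stable}. Let $\phi_r^X$ be a spherical vector as in Lemma~\ref{lemma_generator}, taken equal to $\phi_r$ for almost all $r$. Put
\[
\Pi:=P_X\Bigl(\phi_\infty\otimes\bigotimes_{r\in S}\xi_r\otimes\bigotimes_{r\notin S}\phi_r^X\Bigr).
\]
Since $P_X$ is $T(\A)$-invariant, \eqref{eq_unfold} and Lemma~\ref{lemma_generator} show that
\begin{equation}\label{eq_multiple}
J(\fo,\Phi'')\in\cO\,\Pi\qquad\text{for every allowed choice of $U_\ell$ and $\Phi''$.}
\end{equation}
Apply \eqref{eq_period} to $\Pi$ and to $P_0(\phi)$. The factors at $S$ correspond under conjugation by the $g_r$, and we obtain
\begin{equation}\label{eq_ratio}
|\Pi|^2\in2^\Z\,\kappa^2\,\cL(F)/\cL(A).
\end{equation}

The valuation $\ord_p$ need not be invariant under complex conjugation, so we must also control the conjugate of $z=J(\fo,\Phi')$. Choose a generator $x_0$ of $V$ over $F_k$, and put $\sigma_X(yx_0)=\bar yx_0$. Then $\sigma\sigma_X\in G(\Q)$ conjugates $X$ to $\sigma X\sigma$, so $\sigma\fo\sigma=\fo$. The vector $\phi$ is real, and the $U_r$ and $\Phi_r$ with $r\neq\ell$ are invariant under $\sigma$. By Lemma~\ref{lemma_unique}(ii), we have $\bar z=J(\fo,\Phi'')$, where $\Phi''(Y)=\overline{\Phi'(\sigma Y\sigma)}$ and $U_\ell$ is replaced by $\sigma U_\ell\sigma$. By \eqref{eq_multiple}, we can write $z=b\Pi$ and $\bar z=b'\Pi$ with $b,b'\in\cO$. Hence $z^2=b\,\overline{b'}\,|\Pi|^2$. Since $p$ is odd, (ii) follows from \eqref{eq_ratio}.

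For (iii), suppose that $X'$ has the same characteristic polynomial as $X$ and that its orbit also contributes. Identify $\Q[X']$ with $F$. The Hermitian lines $h_X$ and $h_{X'}$ are isometric at the real places, where both are positive. They are isometric above $S$, where $X$ and $X'$ are conjugate to the same element of $\cN_r$. They are isometric at the remaining non-split places by Theorem~\ref{thm_yang}(i), because both have invariant vectors there. By the Hasse norm theorem they are isometric, and an isometry is an element of $G(\Q)$ that conjugates $X$ to $X'$.
\end{proof}

\begin{proposition}\label{prop_seed}
We have $J(\fo_0,\widehat\Phi_\ell)=c\,\kappa\,N_\ell^{\,n-1}$, where $c$ is a power of $\ell$.
\end{proposition}

\begin{proof}
Apply \eqref{eq_unfold} to $X_0$. For $r\in S$ we have $\xi_r=[T_{0,r}^c:T_{0,r}\cap U_r]\phi_r$, and for $r\notin S\cup\{\ell\}$ we have \eqref{eq_unramified}.

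At $\ell$, use the model $\cS(V_\fl)=\cS(\Q_\ell^n)$, scaled so that $\phi_\ell$ is the indicator function of $\Z_\ell^n$. With $u=\psi(\fl)^{-1}$, the action is $\omega_\ell(g)\xi(x)=u^{-\ord_\ell\det g}\xi(g^{-1}x)$. The absolutely convergent integral
\[
\lambda(\xi)=(1-u)^n\int_{T_{0,\ell}}(\omega_\ell(t)\xi)(e)\,dt
\]
defines a $T_{0,\ell}$-invariant functional with $\lambda(\phi_\ell)=1$. The $T_{0,\ell}^c$-invariant vectors are spanned by the translates of $\phi_\ell$. So $J(\fo_0,\widehat\Phi_\ell)=\kappa\,\lambda(\xi_\ell)$. Inserting the definition of $\xi_\ell$, we see that $\lambda(\xi_\ell)$ is the left-hand side of Proposition~\ref{prop_local}. It remains to note that $(1-u)(\ell-u^{-1})=N_\ell$.
\end{proof}

\subsection{Conclusion of the proofs}\label{subsec_assembly}
We now assemble the numbers $J(\fo,\Phi')$ into a theta series and apply Proposition~\ref{prop_qexp}.

\begin{proof}[Proof of Theorem~\ref{thm_B}]
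We keep the notation of \S\ref{subsec_global} and take $\ell$ large. All constants below are independent of $\ell$.

\emph{Isolating $\fo_0$.} Put $t_0=Q(X_0)$. Suppose that $J(\fo,\widehat\Phi_\ell)\neq0$ and $Q(\fo)=t_0$, and let $f$ be the characteristic polynomial of $\fo$. Its roots are real and bounded in terms of $t_0$. They are integral away from $\ell$. They have valuation at least $-1/n$ at $\ell$, because $\widehat\Phi_\ell$ is supported on $\fP^{-1}$. So the coefficients of $\ell(f-f_0)$ are integers of absolute value at most $C_1\ell$, for some $C_1\geq1$. Choose $m$ with $C_1\ell<2^m\leq2C_1\ell$. If $f\equiv f_0\pmod{2^m}$, then $f=f_0$, and $\fo=\fo_0$ by Propositions~\ref{prop_bound}(iii) and~\ref{prop_seed}.

\emph{The theta series.} Let $\beta$ be the indicator function of the elements of $\fh(\Q_2)$ whose characteristic polynomial is congruent to $f_0$ modulo $2^m$. Put $U^0=\prod_{r\in S}U_r\times\prod_{r\notin S}G(\Z_r)$. Choose representatives $g_1,\dots,g_s$ for $G(\Q)\backslash G(\A_f)/U^0$, and let $w_i$ be the order of $G(\Q)\cap g_iU^0g_i^{-1}$. These choices do not depend on $\ell$. With $\Phi'=\Phi_\ell$ and $U_\ell=I$, define
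\[
\Psi(X)=\beta(X)\sum_{i=1}^s\frac1{w_i}\sum_{g\in g_iU^0/U}\theta(\omega(g)\phi)\,\Phi(g^{-1}Xg).
\]
The transform $\cF_\ell$ commutes with conjugation and with multiplication by $\beta$. Hence
\[
a_t(\Psi)=\sum_{Q(\fo)=t}\beta(\fo)\,J(\fo,\Phi_\ell),\qquad
a_t(\cF_\ell\Psi)=\sum_{Q(\fo)=t}\beta(\fo)\,J(\fo,\widehat\Phi_\ell).
\]
By the first step and Proposition~\ref{prop_seed}, we have $a_{t_0}(\cF_\ell\Psi)=c\,\kappa N_\ell^{\,n-1}$.

The function $\Phi_\ell$ is supported on $\ell^{-1}M_n(\Z_\ell)$ and is invariant under translation by $\ell M_n(\Z_\ell)$. On a fixed compact set, $\beta$ is invariant under translation by $2^m$ times a fixed lattice. So $\Psi$ is a function on $L^\vee/L$ with $L=2^m\ell L'$, where $L'\subset\fh$ is an even lattice independent of $\ell$. The level of $L$ is $O(\ell^4)$.

\emph{The field.} By Proposition~\ref{prop_qexp}, there is an orbit $\fo$ with $Q(\fo)=O(\ell^8)$ and
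\[
\ord_p\bigl(J(\fo,\Phi_\ell)/\kappa\bigr)\leq(n-1)\ord_pN_\ell<\infty .
\]
Let $X\in\fo$ and $F=\Q[X]$. Proposition~\ref{prop_bound} gives (i) and (iii). The characteristic polynomial of $\ell X$ has integer coefficients and is an Eisenstein polynomial at $\ell$. So $F$ is a field in which $\ell$ is totally ramified. The roots of this polynomial are $O(\ell^5)$, and thus $D_F=O(\ell^{5n(n-1)})$.
\end{proof}

\begin{theorem}\label{thm_Sn}
Suppose that $L(\frac12,\chi)\neq0$ and $p\nmid\Nm\ff$. Let $n\geq2$ and let $S$ be a finite set of primes. For large $x$, there are at least $x^{1/(5n^2)}$ totally real $S_n$-fields $F$ with $D_F\leq x$, in which the primes of $S$ split completely, such that
\[
\ord_p\cL(F)\leq n\cdot\ord_p\cL(\Q).
\]
In particular, Theorem~\ref{thm_A} holds.
\end{theorem}

\begin{proof}
We may assume that $S$ contains the primes dividing $pd_k\Nm\ff$. We use induction on $n$. Let $F'=\Q$ if $n=2$, and otherwise let $F'$ be a field given by the theorem in degree $n-1$. Put $A=F'\times\Q$. Then $\ord_p\cL(A)\leq n\cdot\ord_p\cL(\Q)$, and in particular $\cL(A)\neq0$.

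If $n=2$, let $S'=S$. If $n\geq3$, form $S'$ by adding to $S$ two primes, unramified in $F'$, whose Frobenius elements in $S_{n-1}$ are an $(n-1)$-cycle and a transposition. Suppose that a field $F$ has the same completions as $A$ at $S'$. Then the primes of $S$ split completely in $F$. Its Galois group is transitive and contains an $(n-1)$-cycle and a transposition, so it is $S_n$.

The Galois closure over $\Q$ of the ray class field of $k$ modulo $p\ff$ is unramified outside $S$, while that of $F'$ is unramified at $S$. The two are therefore linearly disjoint. By Chebotarev's theorem, a positive density of primes $\ell$ split completely in $A_k$ and have a factor $\fl=(\varpi)$ in $k$ with
\[
\varpi\equiv1\pmod\ff,\qquad\varpi\equiv-1\pmod p .
\]
For these primes, $N_\ell=(1-\varpi)(1-\bar\varpi)\equiv4\pmod p$. For each large one, Theorem~\ref{thm_B} applied to $A$ and $S'$ gives an $S_n$-field with the required splitting and valuation.

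There are $\gg y/\log y$ such primes in $[y,2y]$. The corresponding fields have discriminant $O(y^{5n(n-1)})$, so each is ramified at only $O(1)$ of these primes. We obtain $\gg y/\log y$ distinct fields, which gives the stated count.

To deduce Theorem~\ref{thm_A}, subtract $n\cdot\ord_p\Omega_E$ from both sides of the inequality.
\end{proof}

\section{Non-vanishing in \texorpdfstring{$p$}{p}-adic towers}\label{sec_towers}
In this last section we combine Theorem~\ref{thm_A} with the Katz $p$-adic $L$-function.

\subsection{The Katz measure}
Let $E/\Q$ have CM by an order of $k$, and let $p\geq5$ be a good ordinary prime, with unit root $\alpha$. Let $F$ be a totally real field of degree $n$ in which the primes dividing $pN_E$ split completely. Let $\Gamma$ be the Galois group of the maximal abelian pro-$p$ extension of $F_k$ that is unramified outside $p$. Put $\psi_F=\psi\circ\Nm_{F_k/k}$.

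\begin{theorem}[Katz, Hida--Tilouine]\label{thm_katz}
There is an $O_{\C_p}$-valued measure $\mu$ on $\Gamma$ with the following properties. For every character $\eta$ of finite order, $\int\eta\,d\mu$ vanishes if $L(\bar\psi_F\eta,1)$ does. The total mass $\mu(\Gamma)$ is a $p$-adic unit times $(1-\alpha^{-1})^{2n}\Lalg(E/F)$.
\end{theorem}

This is a special case of \cite{Katz} and \cite[Theorem II]{HT}, for the CM type of $F_k$ induced from $k$; one twists their measure by the character of $E$ and pushes it forward to $\Gamma$. After an isogeny of degree prime to $p$, their periods can be computed on $E\otimes O_F$, and the complex period is then $\Omega_E^{\,n}$ up to a $p$-adic unit. The $p$-adic period, $D_F$ and the index $[O_{F_k}^\times:O_F^\times]$ are $p$-adic units, since $p$ is odd and unramified in $F_k$.

\subsection{Consequences}

\begin{corollary}\label{cor_towers}
Suppose in addition that $a_p(E)\not\equiv1\pmod p$ and $\ord_p\Lalg(E/\Q)=0$. For every $n\geq2$ there are infinitely many totally real $S_n$-fields $F$ such that:
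\begin{enumerate}
\item[i)] $\Lalg(E/F)$ is a $p$-adic unit;
\item[ii)] $L(\bar\psi_F\eta,1)\neq0$ for every character $\eta$ of $\Gamma$ of finite order;
\item[iii)] for every layer $F_m$ of the cyclotomic $\Z_p$-extension of $F$, we have $L(E/F_m,1)\neq0$ and $E(F_m)$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $F$ as in Theorem~\ref{thm_A}, with $S$ containing the primes that divide $pN_E$. Then $\ord_p\Lalg(E/F)\leq0$. The factor $1-\alpha^{-1}$ is a unit and $\mu(\Gamma)$ is integral, so Theorem~\ref{thm_katz} shows that both $\Lalg(E/F)$ and $\mu(\Gamma)$ are units.

Every $\eta$ has $p$-power order. Hence $\int\eta\,d\mu$ is congruent to $\mu(\Gamma)$ modulo the maximal ideal of $O_{\C_p}$, and (ii) follows.

The value $L(E/F_m,1)$ is a product of values in (ii). Since $E$ has CM, it is modular over the totally real field $F_m$. By \cite[Theorem B]{Nekovar}, a modular elliptic curve over a totally real field with non-zero central value has finite Mordell--Weil group. This proves (iii).
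\end{proof}

\end{document}
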